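\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\textsf{Step #1.}}}

\title{\bf\Large On Chromatic Number and Rank of Graphs over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We prove that a graph whose adjacency matrix has rank $r$ over $\F_p$ has chromatic number at most $\exp(r^{1/2+o(1)})$, and that a $(0,1)$-matrix of rank $r$ over $\F_p$ has communication complexity at most $r^{1/2+o(1)}$. For $p=3$ the exponent $1/2$ is best possible. The same theorem settles the approximate duality conjecture of Ben-Sasson and Ron-Zewi for constant bias, up to a factor $r^{o(1)}$ in the exponent. We also show that, for fixed $m$, a matching vector family in $\Z_m^r$ has size at most $\exp(r^{2/3+o(1)})$.

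\medskip\noindent
{\bf AMS Mathematics Subject Classification:} 05C50, 05C15, 11B30, 68Q11.
\end{abstract}

\section{Introduction}

For a graph $G$ and a prime $p$, we write $\rk(G)$ and $\rk_p(G)$ for the ranks of the adjacency matrix of $G$ over $\mathbb{R}$ and over $\F_p$. Thus $\rk_p(G)\leqslant\rk(G)$. The chromatic number is denoted by $\chi(G)$. We call $G$ {\sl reduced} if the rows of its adjacency matrix are distinct and non-zero.

Alon and Seymour \cite{as} showed that $\chi(G)$ can exceed $\rk(G)$. How large it can be is the graph form of the log-rank problem of Lov\'asz and Saks \cite{ls}. Kotlov and Lov\'asz \cite{kl} approached it by proving that a reduced graph of real rank $r$ has $O(2^{r/2})$ vertices. Ghorbani, Mohammadian, and Tayfeh-Rezaie \cite{gmt} brought this bound within a factor of about $8$ of the value conjectured in \cite{ack}. Later Lovett \cite{lov} proved that $\chi(G)\leqslant\exp(O(\sqrt r\log r))$, and Sudakov and Tomon \cite{st} removed the logarithm.

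All these proofs use Euclidean geometry, and their conclusions fail over $\F_2$: for even $r$, the symplectic graph of rank $r$ has $2^r-1$ vertices and chromatic number $2^{r/2}+1$ \cite{gr}. Beniamini, Etgar, and Kirkpatrick \cite{bek} asked what happens to the order over larger finite fields. For odd $p$, a $(0,1)$-matrix of rank $r$ over $\F_p$ is a table of inner products in $\F_p^r$ that are not equidistributed. Such tables are the subject of the following conjecture of Ben-Sasson and Ron-Zewi \cite{bz}; see also \cite{survey}.

\begin{conj}\label{adc}
Let $S,T\subseteq\F_2^r$ and $0<\varepsilon\leqslant1/2$. If $|\E_{a\in S,b\in T}(-1)^{\langle a,b\rangle}|\geqslant\varepsilon$, then the inner product is constant on some $S'\times T'\subseteq S\times T$ of relative size at least $\exp(-O(\sqrt{r\log(1/\varepsilon)}))$.
\end{conj}

In this article, we obtain the relative size $\exp(-r^{1/2+o(1)}/\varepsilon)$ in Conjecture \ref{adc}, and the same bound for two-valued inner products modulo any fixed integer. We deduce that $\chi(G)\leqslant\exp(r^{1/2+o(1)})$ whenever $\rk_p(G)=r$ and $p$ is odd. This determines the exponent for $p=3$. If $G$ is reduced, we also get that its order is at most $2^{r/2+r^{1/2+o(1)}}$, so the growth rate found by Kotlov and Lov\'asz persists in every odd characteristic. The main tool is Theorem \ref{mix}: up to a factor $r^{o(1)}$, subspaces are the only obstruction to the mixing of a symmetrized random walk on $\F_p^r$. We do not remove the $o(1)$, nor do we reach the conjectured dependence on $\varepsilon$. We claim nothing new for the real rank.

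The best earlier bounds known to us have exponent $O(r/\log r)$. They are due to Ben-Sasson, Lovett, and Ron-Zewi \cite{blr} for Conjecture \ref{adc}, and to Bhowmick, Dvir, and Lovett \cite{bdl} for inner products modulo $m$ and matching vector families. Both assume the polynomial Freiman--Ruzsa conjecture, since proved by Gowers, Green, Manners, and Tao \cite{g1,g2}. We use that theorem too, and the square array in the proof of Theorem \ref{diffuse} is borrowed from \cite{g2}. Cohen \cite{coh} proved an inverse theorem for sets $S\subseteq\F_2^r$ with $|S+S|\leqslant|S|^{2-\eta}$. In characteristic $2$, the type $H$ half of Theorem \ref{diffuse} is a statement of that kind and should be credited to him. We also need other torsion and a dual statement, so we give a full proof. Lemma \ref{reg} follows the density increment method of Kelley, Lovett, and Meka \cite{klm}.

\section{Notation and Preliminaries}

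Logarithms are natural. We fix an integer $m\geqslant2$, on which all constants may depend. By a {\sl group} we mean a finite abelian group whose exponent divides $m$. The character group of $\A$ is $\widehat\A$, and $V^\perp$ is the annihilator of a subgroup $V$. Random variables take finitely many values, and $H$ and $I$ denote entropy and mutual information. We write $U_V$ for a uniform element of $V$, and put
$$d[X;Y]=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),$$
where $X',Y'$ are independent copies of $X,Y$. Parts (i) and (ii) below are in \cite[Appendix A]{g1}, and (iii) is \cite[Theorem 1.3]{g2}.

\begin{lem}\label{pfr}
For random elements $X,Y,Z$ of a group, the following hold.
\begin{itemize}
\item[{\rm(i)}] $0\leqslant d[X;Z]=d[Z;X]\leqslant d[X;Y]+d[Y;Z]$.
\item[{\rm(ii)}] If $Z=X+Y$, then
$\E_z\,d[(X|Z=z);(Y|Z=z)]\leqslant3I(X;Y)+2H(Z)-H(X)-H(Y)$.
\item[{\rm(iii)}] There is a subgroup $V$ with $d[X;U_V]=O(d[X;Y])$.
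\end{itemize}
\end{lem}

A {\sl source} is a random element $X$ of a group $\A$ together with a random variable called its {\sl label}. For a source, $H(X)$ always means the entropy conditioned on the label, and $D(X)=\log|\A|-H(X)$. Sources are independent if the pairs (element, label) are independent. A tuple or a sum of sources carries all their labels.

For $V\leqslant\A$, let $X/V$ be the source $X+V$ in $\A/V$. Let $X_V$ be the source in $V$ obtained by appending the coset $X+V$ to the label and subtracting from $X$ a fixed representative of that coset. Then
$$H(X)=H(X/V)+H(X_V)\quad\text{and}\quad D(X)=D(X/V)+D(X_V).$$
If the label is trivial, then $H(X-U_V)=\log|V|+H(X/V)$ gives
\begin{equation}\label{dist}
2d[X;U_V]=H(X/V)+D(X_V).
\end{equation}

To treat $H$ and $D$ together, we attach two {\sl profiles} to a source. Each is a function $h$ on the subgroups $P$ of a group $\Gamma$:
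$$\text{type }H:\ \ \Gamma=\widehat\A,\ \ h(P)=H(X/P^\perp);\qquad\quad\text{type }D:\ \ \Gamma=\A,\ \ h(P)=D(X_P).$$

\begin{lem}\label{prof}
Profiles of either type have the following properties.
\begin{itemize}
\item[{\rm(i)}] $h(0)=0$, $h$ is non-decreasing, and $h(P+R)-h(P)\geqslant h(Q+R)-h(Q)$ whenever $P\leqslant Q$.
\item[{\rm(ii)}] For $P\leqslant Q$, the function $R/P\mapsto h(R)-h(P)$ is a profile of the same type on $Q/P$.
\item[{\rm(iii)}] The profile of a tuple of independent sources with profiles $h_i$ takes the value $\sum_i h_i(P_i)$ at $\prod_i P_i$.
\end{itemize}
\end{lem}

\begin{proof}
For (ii), take the source $(X/Q^\perp)_{P^\perp/Q^\perp}$ in type $H$, and $X_Q/P$ in type $D$. Since profiles are non-negative, $h$ is non-decreasing. Submodularity of entropy gives
$$H(X/V)+H(X/W)\geqslant H(X/(V\cap W))+H(X/(V+W)).$$
Together with $D(X_P)=\log|P|-H(X)+H(X/P)$, this shows that $h$ is submodular in both types, and (i) follows. Part (iii) is clear.
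\end{proof}

We call the profile in (ii) the {\sl piece} $[P,Q]$, and put $h[P,Q]=h(Q)-h(P)$. The profile of several independent copies of a source is again denoted by $h$. It is invariant under permutations of the copies.

Fix an integer $q$, and let $\Delta Q$ be the diagonal of $Q^q$. Define
$$t[P,Q]=h(P^q+\Delta Q)-h(P^q)\quad\text{and}\quad t=t[0,\Gamma]=h(\Delta\Gamma).$$
Thus $t[P,Q]$ is the quantity $t$ computed for the piece $[P,Q]$. For independent copies $X_1,\ldots,X_q$, we have
\begin{equation}\label{meaning}
t=\begin{cases}H(X_1+\cdots+X_q)&\text{in type }H,\\ qD(X)-D(X_2-X_1,\ldots,X_q-X_1)&\text{in type }D.\end{cases}
\end{equation}
Lemma \ref{prof} gives $h(\Gamma)\leqslant t\leqslant qh(\Gamma)$. Since $P^q+\Delta Q\leqslant Q^q$, it also gives
\begin{equation}\label{super}
t[P,R]\geqslant t[P,Q]+t[Q,R]\qquad(P\leqslant Q\leqslant R).
\end{equation}
Finally, a profile is {\sl $C$-diffuse} if $h(\Gamma)-h(P)\leqslant C^{-1}\log[\Gamma:P]$ for all $P\leqslant\Gamma$.

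\section{Random walks}

In this section, we bound the mixing time of a random walk in terms of subgroups. The key fact is that $t$ is nearly as large as possible for a diffuse profile.

\begin{thm}\label{diffuse}
For every positive multiple $q$ of $m$, there is $C\geqslant1$ such that every $C$-diffuse profile satisfies $t\geqslant(q-2)h(\Gamma)$.
\end{thm}

\begin{proof}
Fix the type. Let $\kappa(C)$ be the infimum of $t/h(\Gamma)$ over all $C$-diffuse profiles with $h(\Gamma)>0$, on all groups. This is non-decreasing in $C$; let $\kappa$ be its limit. It suffices to show that $\kappa\geqslant q-1$, so suppose that $\kappa<q-1$.

Let $\eta>0$ be small, and choose $C_0\geqslant1/\eta$ with $\kappa(C_0)\geqslant\kappa-\eta$. Implied constants in this proof depend only on $q$ and $m$. Put $N=q^2$, and regard the elements of $\Gamma^N$ as arrays indexed by $(i,j)\in\Z_q^2$. For $S\leqslant\Z_m^N$ and $P\leqslant\Gamma$, let $SP\leqslant\Gamma^N$ be generated by the arrays $s\gamma$ with $s\in S$ and $\gamma\in P$. A piece $[S'\Gamma,S\Gamma]$ with $S'\leqslant S$ is called {\sl linear}.

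\step{1} There is a profile with $h_0=h(\Gamma)>0$ and $t\leqslant(\kappa+O(\eta))h_0$ for which all linear pieces are $C_0$-diffuse.

Start with a $C_1$-diffuse profile with $h(\Gamma)>0$ and $t\leqslant(\kappa+\eta)h(\Gamma)$, where $C_1$ is chosen below. Take $P\leqslant\Gamma$ minimizing
$$\sum_{S\leqslant\Z_m^N}h(SP)+\frac{\log[\Gamma:P]}{m^NC_0}.$$
Given $Q\leqslant SP$, let $P'=\{\gamma\in P: s\gamma\in Q\text{ for all }s\in S\}$. Then $SP'\leqslant Q$ and $\log[P:P']\leqslant m^N\log[SP:Q]$. By minimality and monotonicity,
$$h(SP)-h(Q)\leqslant h(SP)-h(SP')\leqslant C_0^{-1}\log[SP:Q].$$
So all linear pieces of the profile $[0,P]$ are $C_0$-diffuse. Comparing $P$ with $\Gamma$ gives $\log[\Gamma:P]=O(C_0)h(\Gamma)$. Hence $h(P)\geqslant(1-\eta)h(\Gamma)$ if $C_1$ is a large enough multiple of $C_0/\eta$. As $t[0,P]\leqslant t$, the profile $[0,P]$ is as required. We work with it from now on, and write $\Gamma$ for $P$.

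\step{2} Every linear piece satisfies $t[P,Q]=\kappa h[P,Q]+O(\eta)h_0$.

By Step 1, $t[P,Q]\geqslant(\kappa-\eta)h[P,Q]$, and the same holds for $[0,P]$ and $[Q,\Gamma^N]$. By (\ref{super}), the three left-hand sides add up to at most $t[0,\Gamma^N]=Nt\leqslant(\kappa+O(\eta))h(\Gamma^N)$. This gives the upper bound.

\step{3} Let $\mathcal R$, $\mathcal C$, and $\mathcal O$ consist of the arrays whose entries depend only on $i$, only on $j$, and on neither. Then
$$h(\mathcal R)+h(\mathcal C)-h(\mathcal O)-h(\mathcal R+\mathcal C)=O(\eta)h_0.$$

View an array as $q$ columns, each in $\Gamma^q$. The pieces $[0,\Gamma^q]$, $[0,\Delta\Gamma]$, and $[\Delta\Gamma,\Gamma^q]$ of one column are linear, and
$$t[0,\Gamma^q]=h(\mathcal R),\quad t[0,\Delta\Gamma]=h(\mathcal O),\quad t[\Delta\Gamma,\Gamma^q]=h(\mathcal R+\mathcal C)-h(\mathcal C).$$
Now apply Step 2 to each of them.

\medskip
Let $L_1$, $L_2$, and $L_3$ consist of the arrays of the forms $\gamma+i\alpha$, $\gamma+j\alpha$, and $\gamma+(i+j)\alpha$, where $\alpha,\gamma\in\Gamma$. These are well defined because $m$ divides $q$. They differ by permutations of $\Z_q^2$, so the three numbers $h[\mathcal O,L_k]$ have a common value $u$. Put $L=L_1+L_2$.

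\step{4} Some linear piece has size $h[P,Q]=v\geqslant u-O(\eta)h_0$ and is the profile of a source $F$ with the following property: for each value $w$ of the label there is a subgroup $V_w$, such that $\E_w\,d[(F|w);U_{V_w}]=O(\eta)h_0$.

Since $L_1\leqslant\mathcal R$ and $L_2\leqslant\mathcal C$, Step 3 and Lemma \ref{prof}\,(i) give
$$0\leqslant2u-h[\mathcal O,L]=O(\eta)h_0.$$
We have $L/\mathcal O\cong\Gamma^2$, and under this isomorphism the $L_k/\mathcal O$ are the two axes and the diagonal. So $[\mathcal O,L]$ is the profile of a source $(Y_1,Y_2)$ in $\A^2$.

In type $H$, put $Z=Y_1+Y_2$; each of $Y_1,Y_2,Z$ has entropy $u$. In type $D$, put $Z=Y_1-Y_2$; then $D$ takes the value $h[\mathcal O,L]-u$ on each of $Y_1,Y_2,Z$. In both cases the three entropies are equal, and $I(Y_1;Y_2)=2u-h[\mathcal O,L]$, conditionally on the label.

Let $F$ be $Y_1$ with $Z$ appended to its label. Its profile is $[L_3,L]$ in type $H$, and $[\mathcal O,L_3]$ in type $D$. Apply Lemma \ref{pfr}\,(ii) to $(Y_1,\pm Y_2)$ for each value of the old label, and then Lemma \ref{pfr}\,(iii) for each value of the new one. Averaging proves the claim.

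\step{5} $u=O(\eta)h_0$.

Let $h_w$ be the profile of $(F|w)$. The average of the $h_w$ is the profile of $F$, which is $C_0$-diffuse. Put $J_w=V_w^\perp$ in type $H$, and $J_w=V_w$ in type $D$. By (\ref{dist}),
$$\E\,h_w(J_w)=O(\eta)h_0\quad\text{and}\quad\E\log[\Gamma:J_w]\leqslant v+O(\eta)h_0.$$
Take independent labels $w_1,\ldots,w_q$, and let $h'$ be the profile of the tuple of independent variables $(F|w_k)$. Put $P_1=\Gamma$ and $P_{k+1}=P_k\cap J_{w_k}$. The subgroup $\Delta P_{k+1}$ lies in the product which has $J_{w_k}$ in place $k$ and $\Gamma$ elsewhere. Thus Lemma \ref{prof} yields
$$h'(\Delta P_k)-h'(\Delta P_{k+1})\geqslant h_{w_k}(J_{w_k}+P_k)-h_{w_k}(J_{w_k})\geqslant h_{w_k}(P_k)-h_{w_k}(J_{w_k}).$$
As $P_k$ is independent of $w_k$, diffuseness gives
$$\E\,h_{w_k}(P_k)\geqslant v-C_0^{-1}\E\log[\Gamma:P_k]\geqslant v-O(\eta)h_0.$$
Summing over $k$, we find that the quantity $t$ of $F$ is at least $qv-O(\eta)h_0$. By Step 2, it is at most $\kappa v+O(\eta)h_0$. Since $q-\kappa>1$, we get $v=O(\eta)h_0$, and the claim follows from Step 4.

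\medskip
We now finish the proof. Let $W$ be the sum of $L_1$ and the $q-1$ subgroups obtained from it by interchanging two consecutive rows. All of them contain $\mathcal O$, so Lemma \ref{prof}\,(i) gives $h(W)\leqslant h(\mathcal O)+qu$. Also $W$ contains every array in which two consecutive rows are constant, with values $\alpha$ and $-\alpha$, and the other rows vanish. So $W$ and the arrays of $\mathcal R$ supported on the last row generate $\mathcal R$. Hence $h(W)\geqslant qt-t$.

By Step 2, $h(\mathcal O)=t[0,\Delta\Gamma]=\kappa t+O(\eta)h_0$. Therefore $(q-1-\kappa)t=O(\eta)h_0$. As $t\geqslant h_0$, this is a contradiction for small $\eta$.
\end{proof}

For a source $X$ in $\A$, let $\rho(X)$ be the largest $\rho\in[0,1]$ such that
$$H(X/V)\geqslant\rho\log[\A:V]\quad\text{for all }V\leqslant\A.$$
Passing to a quotient, or adding an independent source, does not decrease $\rho$.

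\begin{lem}\label{grow}
Let $q\geqslant6$ and $C$ be as in Theorem \ref{diffuse}. Let $X_1,\ldots,X_q$ be independent copies of a source $X$, and put $\rho=\rho(X)$.
\begin{itemize}
\item[{\rm(i)}] $\rho(X_1+\cdots+X_q)\geqslant\min\{(q-3)\rho,\,1/(Cq)\}$.
\item[{\rm(ii)}] $1-\rho(X_1-X_2)\leqslant(1-c\rho)(1-\rho)$, where $c>0$ depends only on $m$.
\item[{\rm(iii)}] If $\rho\geqslant1-1/C$, then $1-\rho(X_1-X_2)\leqslant2(1-\rho)/(q-1)$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to prove the corresponding entropy bounds in $\A$ itself, since they can then be applied to each quotient. Put $n=\log|\A|$.

For (i), the entropy of the sum is at least $H(X)$, so we may assume that $H(X)\leqslant n/(Cq)$. Choose $V$ minimizing $H(X/V)+C^{-1}\log|V|$. Then $\log|V|\leqslant CH(X)\leqslant n/q$, and the type $H$ profile of $X/V$ is $C$-diffuse. By Theorem \ref{diffuse} and (\ref{meaning}),
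$$H(X_1+\cdots+X_q)\geqslant(q-2)H(X/V)\geqslant(q-2)(1-1/q)\rho n\geqslant(q-3)\rho n.$$

For (ii), let $e=D(X)-D(X_1-X_2)$. This is the average of $d[(X|w);(X|w')]$ over independent labels $w,w'$. Fix $w$ for which the average over $w'$ is at most $e$. Lemma \ref{pfr}\,(iii) gives $V$ with $d[(X|w);U_V]=O(e)$. By Lemma \ref{pfr}\,(i) and (\ref{dist}), we have $H(X/V)+D(X_V)=O(e)$. Hence
$$\rho D(X)\leqslant\rho\log[\A:V]+D(X_V)=O(e),$$
that is, $D(X_1-X_2)\leqslant(1-c\rho)D(X)$.

For (iii), the hypothesis says that the type $D$ profile of $X$ is $C$-diffuse. By subadditivity of entropy, Theorem \ref{diffuse}, and (\ref{meaning}),
$$(q-1)D(X_1-X_2)\leqslant D(X_2-X_1,\ldots,X_q-X_1)\leqslant2D(X).\qedhere$$
\end{proof}

\begin{thm}\label{mix}
For every $\delta>0$, there is $C'$ with the following property. Let $n\geqslant\max\{2,\log|\A|\}$, and let $X$ be a source in $\A$ with $\rho(X)\geqslant\theta\geqslant1/n$. If $k\geqslant C'n^\delta/\theta$ is even, then independent copies of $X$ satisfy
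$$D(X_1-X_2+\cdots+X_{k-1}-X_k)\leqslant1/n.$$
\end{thm}

\begin{proof}
We apply the three parts of Lemma \ref{grow} in turn. At most $1+\log(1/\theta)/\log(q-3)$ applications of (i) raise $\rho$ to $1/(Cq)$. A number of applications of (ii) depending only on $q$ and $m$ raises it to $1-1/C$. Then $\lceil2\log n/\log\frac{q-1}{2}\rceil$ applications of (iii) raise it to $1-n^{-2}$, so that $D\leqslant1/n$.

The result is a signed sum with equally many signs of each kind. If $q$ is large in terms of $\delta$, it has $O_\delta(n^\delta/\theta)$ terms. Adding further independent differences does not increase $D$.
\end{proof}

\section{Main Results}

Let $\mu$ and $\nu$ be probability distributions on $\A$ and $\widehat\A$, and draw $a\sim\mu$ and $b,b'\sim\nu$ independently. We write characters multiplicatively, and put
$$\beta=\E\,b(a)\quad\text{and}\quad\varphi(b)=\E_a\,b(a).$$
The pair $(\mu,\nu)$ is {\sl two-valued} if $b(a)$ takes at most two values. We first pass to a rectangle on which the characters are almost uncorrelated.

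\begin{lem}\label{reg}
Let $|\beta|\geqslant\varepsilon>0$ and $k\geqslant1$. There are sets $S,T$ with $\mu(S)\nu(T)\geqslant e^{-K}$ such that, after conditioning $\mu$ on $S$ and $\nu$ on $T$,
$$|\beta|\geqslant\varepsilon\quad\text{and}\quad\E\,|\varphi(b\overline{b'})|^k=O(|\beta|^{2k}).$$
Here $K=O(k/\varepsilon^2)$ if $(\mu,\nu)$ is two-valued, and $K=O(k^2/\varepsilon^4)$ in general. The implied constants depend only on $m$.
\end{lem}

\begin{proof}
Let $\beta(S,T)$ be the mean of $b(a)$ on $S\times T$. In the general case, put $f(S,T)=|\beta(S,T)|$. In the two-valued case, fix a value of probability at least $1/2$, and let $f(S,T)$ be its probability on $S\times T$; note that $|\beta(S,T)|$ is then a non-decreasing function of $f(S,T)$ on $[1/2,1]$.

Choose $S,T$ maximizing $Kf(S,T)+\log\mu(S)+\log\nu(T)$. Then $\mu(S)\nu(T)\geqslant e^{-K}$, and $f$ has not decreased. Condition on $S$ and $T$, and write $f=f(S,T)$. We still have $|\beta|\geqslant\varepsilon$, and for all $S'\subseteq S$ and $T'\subseteq T$ of positive measure,
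\begin{equation}\label{spread}
f(S',T')\leqslant f+\frac1K\log\frac1{\mu(S')\nu(T')}.
\end{equation}
Take $T'=T\setminus\{b\}$, and use $-\log(1-x)\leqslant x/(1-x)$. For every $b$ in the support of $\nu$, we get
\begin{equation}\label{low}
f(S,\{b\})\geqslant f-1/K,\quad\text{respectively}\quad\mathrm{Re}\big(\varphi(b)\overline\beta/|\beta|\big)\geqslant|\beta|-1/K,
\end{equation}
in the two-valued case and in the general case. This is trivial if $\nu$ is a point mass.

Fix $b'$, and split $S$ into at most $m$ classes $S_s$ according to the value $s=b'(a)$. Let $\nu(T')\geqslant e^{-\tau}$, and put $x_s=\mu(S_s)$ and $z_s=\beta(S_s,T')$. We claim that
\begin{equation}\label{dev}
\sum_sx_s|z_s-\beta|\leqslant c_1(\tau+1)/R,
\end{equation}
where $c_1$ depends only on $m$, and $R=K$ in the two-valued case and $R=\sqrt K$ in general.

In the two-valued case, (\ref{spread}) and (\ref{low}) give
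$$\sum_sx_s|f(S_s,T')-f|=2\sum_sx_s\big(f(S_s,T')-f\big)_++f-f(S,T')\leqslant\frac{2\tau+2\log m+1}{K},$$
and $|z_s-\beta|\leqslant2|f(S_s,T')-f|$. In the general case, they give
$$\sum_sx_s|z_s-\beta|^2=\sum_sx_s\big(|z_s|^2-|\beta|^2\big)+2\,\mathrm{Re}\big(\overline\beta(\beta-\beta(S,T'))\big)\leqslant\frac{2(\tau+\log m+1)}{K},$$
and we apply the Cauchy--Schwarz inequality. This proves (\ref{dev}).

Consider the two functions $\varphi(b)-\beta$ and $\varphi(b\overline{b'})-\beta\,\overline{\varphi(b')}$ of $b$. Their means on $T'$ are $\sum_sx_s(z_s-\beta)$ and $\sum_sx_s\overline s(z_s-\beta)$, so both are bounded by (\ref{dev}). Take for $T'$ the set on which the real or the imaginary part exceeds this bound with a given sign. It follows that each function exceeds $2c_1(\tau+1)/R$ in modulus with probability at most $4e^{-\tau}$. Hence
$$\Pr\big[\,|\varphi(b\overline{b'})|>|\beta|^2+4c_1(\tau+1)/R\,\big]\leqslant8e^{-\tau}\qquad(\tau\geqslant0).$$
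Choose $K$ so that $R=8c_1k/\varepsilon^2$. Then $|\varphi(b\overline{b'})|^k>|\beta|^{2k}e^{(\tau+1)/2}$ has probability at most $8e^{-\tau}$. Integrating completes the proof.
\end{proof}

We can now prove our main theorem.

\begin{thm}\label{main}
Let $\delta>0$, $n=\max\{2,\log|\A|\}$, and $|\beta|\geqslant\varepsilon>0$. There is a subgroup $V\leqslant\A$ such that some coset of $V$ has $\mu$-measure at least $e^{-K}$ and some coset of $V^\perp$ has $\nu$-measure at least $e^{-K}$, where
$$K=\begin{cases}O_\delta(n^{1/2+\delta}/\varepsilon)&\text{if $(\mu,\nu)$ is two-valued},\\ O_\delta(n^{2/3+\delta}/\varepsilon^{4/3})&\text{in general}.\end{cases}$$
\end{thm}

\begin{proof}
Put $\theta=n^{-1/2}\varepsilon^{-1}$ in the first case, and $\theta=n^{-1/3}\varepsilon^{-4/3}$ in the second. The choice $V=\A$ always works with $K=n$, so we may assume that $\theta\leqslant1$ and that $n$ is large. Let $k=O_\delta(n^{\delta/2}/\theta)$ be an even integer as in Theorem \ref{mix}, applied with $\delta/2$. Condition $\mu$ and $\nu$ as in Lemma \ref{reg}. The cost of this is within the stated bound on $K$.

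Choose $V$ minimizing $H(a/V)+\theta\log|V|$. Then $H(a/V)\leqslant\theta n$, so some coset of $V$ has measure at least $e^{-\theta n}$. Comparing $V$ with its subgroups shows that $\rho(a_V)\geqslant\theta$.

Let $\sigma=a_1-a_2+\cdots-a_k$, where the $a_i$ are independent copies of $a$. Given the cosets $a_i+V$, the element $\sigma$ lies in a known coset of $V$; let $\sigma'$ be uniform on that coset. By Theorem \ref{mix} for the source $a_V$ and Pinsker's inequality, the total variation distance between $\sigma$ and $\sigma'$ is at most $n^{-1/2}$.

Put $\psi(x)=\E_b\,b(x)$. Then
$$\E\,\psi(\sigma)=\E\,|\varphi(b)|^k\geqslant|\beta|^k\quad\text{and}\quad\E\,|\psi(\sigma)|^2=\E\,|\varphi(b\overline{b'})|^k=O(|\beta|^{2k}).$$
By the Paley--Zygmund inequality, $|\psi(\sigma)|\geqslant|\beta|^k/2$ with probability at least some $c_2>0$ depending only on $m$. As $n$ is large, the same event holds for $\sigma'$ with probability at least $c_2/2$. Averaging $|\psi|^2$ over a coset of $V$ kills all pairs with $b\overline{b'}\notin V^\perp$. Therefore
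$$\Pr[\,b\overline{b'}\in V^\perp]\geqslant\E\,|\psi(\sigma')|^2\geqslant c_2\varepsilon^{2k}/8.$$
So some coset of $V^\perp$ has measure at least $c_2\varepsilon^{2k}/8$. Both $\theta n$ and $k\log(1/\varepsilon)$ are within the stated bound on $K$.
\end{proof}

\begin{cor}\label{dual}
For every $\delta>0$, the conclusion of Conjecture \ref{adc} holds with relative size $\exp(-O_\delta(r^{1/2+\delta}/\varepsilon))$.
\end{cor}

\begin{proof}
For $m=2$, every pair is two-valued. On the cosets $a_0+V$ and $b_0V^\perp$ given by Theorem \ref{main}, we have $b(a)=b_0(a)b(a_0)/b_0(a_0)$. Keep the more frequent value of $b_0(a)$ and the more frequent value of $b(a_0)$.
\end{proof}

\begin{thm}\label{graphs}
Let $p$ be an odd prime and $\delta>0$. There is $C=C(p,\delta)$ such that the following hold for all $r\geqslant1$.
\begin{itemize}
\item[{\rm(i)}] Every $(0,1)$-matrix of rank $r$ over $\F_p$ has deterministic communication complexity at most $Cr^{1/2+\delta}$.
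\item[{\rm(ii)}] If $\rk_p(G)=r$, then $\chi(G)\leqslant\exp(Cr^{1/2+\delta})$.
\item[{\rm(iii)}] If $G$ is reduced and $\rk_p(G)=r$, then $G$ has at most $2^{r/2+Cr^{1/2+\delta}}$ vertices.
\end{itemize}
For $p=3$, the exponent $1/2$ in {\rm(i)} and {\rm(ii)} cannot be lowered.
\end{thm}

\begin{proof}
Write a $(0,1)$-matrix $M$ of rank at most $r$ as $M_{xy}=\langle a_x,b_y\rangle$ with $a_x,b_y\in\F_p^r$. The uniform distributions on the rows and columns give a two-valued pair, with values $1$ and $e^{2\pi i/p}$. So $|\beta|\geqslant\cos(\pi/p)\geqslant1/2$, and Theorem \ref{main} applies with $K=O(r^{1/2+\delta})$. One of $V$ and $V^\perp$ has dimension at most $r/2$. Hence
\begin{itemize}
\item[$(*)$] at least an $e^{-K}$ fraction of the rows of $M$, or of its columns, lies in an affine subspace of dimension at most $r/2$.
\end{itemize}
An affine subspace of dimension $s$ contains at most $2^s$ vectors with entries in $\{0,1\}$, since some $s$ coordinates determine its points. Together with $(*)$, this proves (iii).

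For (i), we argue as Nisan and Wigderson \cite{nw}. Let $\ell(r)$ be the number of leaves needed by a protocol for a matrix of rank at most $r$, in the worst case. After deleting repeated rows and columns, $M$ has at most $4^r$ entries. The appropriate player announces whether the input lies in the set given by $(*)$. If it does, the rank drops to at most $r/2+1$. Otherwise an $e^{-K}$ fraction of the entries is discarded, and the step is repeated. Nothing is left after $O(re^K)$ repetitions. Thus $\ell(2)=O(1)$ and
$$\ell(r)\leqslant O(re^K)\,\ell(\lfloor r/2\rfloor+1)\qquad(r\geqslant3),$$
which gives $\log\ell(r)=O(r^{1/2+\delta})$. A protocol with $\ell$ leaves can be balanced to depth $O(\log\ell)$ \cite[Lemma 2.8]{kn}, so (i) follows.

For (ii), color each vertex $x$ by the leaf reached on the input $(x,x)$. Such a leaf is an all-zero rectangle, so the coloring is proper.

Finally, take a non-degenerate alternating form on $\F_3^{2s}$, and join two non-zero vectors if they are not orthogonal. Over $\F_3$, the adjacency matrix has entries $\langle x,y\rangle^2$, so its rank is at most $s(2s+1)$. An independent set spans a totally isotropic subspace, and so has at most $3^s-1$ elements. Hence $\chi\geqslant3^s+1$, and any protocol has at least that many leaves.
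\end{proof}

We end with an application of the general case of Theorem \ref{main}. A {\sl matching vector family} of size $N$ in $\Z_m^r$ consists of vectors $u_1,\ldots,u_N$ and $v_1,\ldots,v_N$ such that $\langle u_i,v_j\rangle=0$ if and only if $i=j$. These families underlie the matching vector constructions of locally decodable codes; see \cite{bdl}.

\begin{thm}\label{mv}
For fixed $m$ and $\delta>0$, every matching vector family in $\Z_m^r$ has size at most $\exp(O(r^{2/3+\delta}))$.
\end{thm}

\begin{proof}
Regard the $v_j$ as characters $b_j$. We repeatedly pass to a subfamily. Each time, we replace $\A$ by the group generated by the remaining $u_i$, modulo the common kernel of the remaining $b_j$. None of the numbers $|l\A|$, for $0<l<m$, increases under this operation.

Let $e$ be the exponent of $\A$, and suppose that the current size is $N\geqslant2m$. Since
$$\sum_{l=0}^{e-1}\E_{i,j}\,b_j(lu_i)=\frac eN\leqslant\frac12,$$
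some $l$ with $0<l<e$ satisfies $|\E_{i,j}\,b_j(lu_i)|\geqslant1/(2m)$. Note that $l\A\neq0$.

If $|l\A|\leqslant m^4$, keep the indices on which $lu_i$ takes its most frequent value. Then $b_j(lu_i)=b_j(lu_j)=1$ throughout, so $l\A$ becomes trivial. Otherwise, apply Theorem \ref{main} with $\delta/2$ to the points $lu_i$ of $l\A$ and the restrictions of the $b_j$. One of $V$ and $V^\perp$ has order at most $|l\A|^{1/2}$; keep the indices lying in its large coset. The new value of $|l\A|$ is then at most $m|l\A|^{1/2}\leqslant|l\A|^{3/4}$.

So the process stops, with $N<2m$, after $O(\log(r+1))$ steps. Each step keeps at least an $\exp(-O(r^{2/3+\delta/2}))$ fraction of the family.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ack} S. Akbari, P.J. Cameron, and G.B. Khosrovshahi, Ranks and signatures of adjacency matrices, manuscript.
\bibitem{as} N. Alon and P.D. Seymour, A counterexample to the rank-coloring conjecture, J. Graph Theory 13 (1989).
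\bibitem{bek} G. Beniamini, A. Etgar, and Y. Kirkpatrick, The $\F_2$-rank and size of graphs, arXiv:2206.11625.
\bibitem{blr} E. Ben-Sasson, S. Lovett, and N. Ron-Zewi, An additive combinatorics approach relating rank to communication complexity, J. ACM 61 (2014).
\bibitem{bz} E. Ben-Sasson and N. Ron-Zewi, From affine to two-source extractors via approximate duality, SIAM J. Comput. 44 (2015).
\bibitem{bdl} A. Bhowmick, Z. Dvir, and S. Lovett, New bounds for matching vector families, SIAM J. Comput. 43 (2014).
\bibitem{coh} A. Cohen, preprint on sets of moderate doubling in $\F_2^n$, 2025 (cited from memory; not used in the proofs).
\bibitem{gmt} E. Ghorbani, A. Mohammadian, and B. Tayfeh-Rezaie, On order and rank of graphs, Combinatorica 35 (2015), 655--668.
\bibitem{gr} C.D. Godsil and G.F. Royle, Chromatic number and the 2-rank of a graph, J. Combin. Theory Ser. B 81 (2001).
\bibitem{g1} W.T. Gowers, B. Green, F. Manners, and T. Tao, On a conjecture of Marton, Ann. of Math. 201 (2025).
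\bibitem{g2} W.T. Gowers, B. Green, F. Manners, and T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.
\bibitem{klm} Z. Kelley, S. Lovett, and R. Meka, Explicit separations between randomized and deterministic number-on-forehead communication, Proc. STOC 2024.
\bibitem{kl} A. Kotlov and L. Lov\'asz, The rank and size of graphs, J. Graph Theory 23 (1996), 185--189.
\bibitem{kn} E. Kushilevitz and N. Nisan, Communication Complexity, Cambridge University Press, 1997.
\bibitem{ls} L. Lov\'asz and M. Saks, Lattices, M\"obius functions and communication complexity, Proc. FOCS 1988.
\bibitem{survey} S. Lovett, Recent advances on the log-rank conjecture in communication complexity, Bull. EATCS 112 (2014).
\bibitem{lov} S. Lovett, Communication is bounded by root of rank, J. ACM 63 (2016).
\bibitem{nw} N. Nisan and A. Wigderson, On rank vs. communication complexity, Combinatorica 15 (1995).
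\bibitem{st} B. Sudakov and I. Tomon, Matrix discrepancy and the log-rank conjecture, Math. Program. (2025).
\end{thebibliography}

\end{document}
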